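\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}

\title[Characterisation of $\mathbb{A}^1$-connected varieties]{Weak approximation and characterisation of $\mathbb{A}^1$-connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth projective variety in characteristic zero is $\A^1$-connected if and only if it is retract rational with power series in place of polynomials, and if and only if it satisfies weak approximation over every large field. This settles the henselian form of a question of Asok and Morel. More generally, over any large field, $R$-equivalence is the only obstruction to weak approximation on separably rationally connected varieties.
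\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How close is an $\A^1$-connected variety to affine space? Choudhury and Roy \cite{CR} showed that an $\A^1$-connected smooth complex surface is dominated by affine lines, and deduced that the plane is the only $\A^1$-contractible smooth affine surface in characteristic zero. In arbitrary dimension the basic problem is a birational one. A variety is \emph{retract rational} if some dense open subset of it is a retract of an open subset of an affine space. In characteristic zero, a retract rational smooth projective variety is $\A^1$-connected. Asok and Morel asked about the converse \cite[Remark 2.3.11]{AM}.

The two conditions are of different kinds. The first gives a parametrisation, and with it a lifting property for local rings \cite[Theorem 3.8]{Sal} and weak approximation over all fields. The second only gives chains of rational curves between points that are already known. They are known to be equivalent for certain groups: for tori by Colliot-Th\'el\`ene and Sansuc \cite{CTS}, and for semisimple simply connected groups by recent work of Sawant \cite{Saw}. These proofs rely on the group structure. In the other direction, Fiammengo and L\"uders \cite{FL} found rationally connected varieties which have a decomposition of the diagonal and are not $\A^1$-connected.

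Here we show that, for every smooth projective variety, $\A^1$-connectedness is exactly the henselian version of retract rationality. The question of Asok and Morel in its original form remains open; Remark \ref{remains} says what is missing. Throughout, $k$ is a field of characteristic zero and varieties are geometrically integral.

\subsection{$\A^1$-connected smooth projective varieties}

Let $X\subset\PP^N_k$ have homogeneous ideal $I\subset k[x_0,\dots,x_N]$, and put $\widehat I=I\cdot k[[x_0,\dots,x_N]]$.

\begin{definition}\label{retraction}
A \emph{formal retraction} onto $X$ is a tuple $f=(f_0,\dots,f_N)$ of elements of $k[[x_0,\dots,x_N]]$ such that
\begin{enumerate}
\item[(a)] $G(f_0,\dots,f_N)=0$ for every homogeneous $G\in I$;
\item[(b)] $x_if_j-x_jf_i\in\widehat I$ for all $i,j$;
\item[(c)] some $f_i$ is not in $\widehat I$.
\end{enumerate}
It is \emph{algebraic} if the $f_i$ lie in the henselisation $k\langle x_0,\dots,x_N\rangle$ of the local ring at the origin, and \emph{polynomial} if they are polynomials.
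\end{definition}

Thus $f$ is a germ at the origin of a rational map $\A^{N+1}\dashrightarrow X$ which extends the projection from the affine cone over $X$.

A \emph{place} of a field $F$ is an equivalence class of non-trivial absolute values, archimedean or not. An $F$-variety $X$ satisfies \emph{weak approximation} if $X(F)$ is dense in $\prod_{v\in S}X(F_v)$ for every non-empty finite set $S$ of places. Large fields, in the sense of Pop, are recalled in Section \ref{first}. They include $k((x_1,\dots,x_m))$ for every $m\geq1$. Our main result is the following.

\begin{theorem}\label{main}
For a smooth projective variety $X\subset\PP^N_k$ the following are equivalent.
\begin{enumerate}
\item $X$ is $\A^1$-connected.
\item $X$ satisfies weak approximation over every large field $F\supset k$.
\item There is a dense open $U\subset X$ such that $U(B_{\mathfrak p})\to U(\kappa(\mathfrak p))$ is surjective for every henselian local $k$-algebra $B$ and every prime $\mathfrak p\subset B$.
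\item There is an algebraic retraction onto $X$.
\item There is a formal retraction onto $X$.
\end{enumerate}
\end{theorem}

If one deletes ``large'' from (2), or deletes ``henselian'' from (3), or writes ``polynomial'' in (4), the resulting condition is equivalent to retract rationality (Remark \ref{classical}). For $k=\mathbb C$, algebraic power series converge. So $X$ is $\A^1$-connected if and only if the projection from its cone extends to a meromorphic map from a small ball about the vertex to $X$.

The key step is an approximation theorem which holds in any characteristic and does not assume $\A^1$-connectedness.

\begin{theorem}\label{approx}
Let $F$ be a large field, $S$ a non-empty finite set of places of $F$, and $X$ a smooth projective separably rationally connected $F$-variety. A family $(y_v)\in\prod_{v\in S}X(F_v)$ lies in the closure of $X(F)$ if and only if there is $x\in X(F)$ which is $R$-equivalent to $y_v$ over $F_v$ for every $v\in S$. In particular this closure is open.
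\end{theorem}

No relation is assumed between $S$ and the reason for which $F$ is large, and there is no condition of good reduction. For instance, $S$ may consist of the orders of vanishing along any prime divisors of $\Spec k[[x_1,\dots,x_m]]$. When $X$ is defined over $k$, the theorem says that the sheaf $\pi_0^{\A^1}(X)$ accounts for the whole failure of weak approximation over large fields.

The link between $R$-equivalence and weak approximation goes back to \cite{CTS} for tori. For other groups see \cite{CGP} and \cite[Theorem 3]{Saw}. For rationally connected varieties over function fields of curves it was developed by Roth and Starr \cite{RS} and by Hu \cite{Hu}, following Hassett and Tschinkel \cite{HT}. Our proof smooths a comb with a constant handle and Galois conjugate teeth. That device is due to Koll\'ar \cite{Ko99}, and was applied to Galois covers by Colliot-Th\'el\`ene \cite{CT}. Largeness gives smoothings defined over $F$, but by its definition it says nothing about their $v$-adic position. The additional ingredient, Lemma \ref{accumulation}, places them close to the comb at all the places of $S$ at once.

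\subsection{Organization of the article}

Section \ref{first} collects the known results that we use. Theorem \ref{approx} is proved in Section \ref{existence}. Section \ref{series} passes between power series and $R$-equivalence. Section \ref{charac} contains the proof of Theorem \ref{main}, with applications to open varieties and to the Grunwald problem. In Section \ref{rc} we show that rational connectedness is related to unirationality as $\A^1$-connectedness is related to retract rationality (Theorem \ref{rcthm}).

\section{First properties of $R$-equivalence and large fields}\label{first}

For a proper scheme $X$ over a field $K$, \emph{$R$-equivalence} on $X(K)$ is the equivalence relation generated by $\gamma(0)\sim\gamma(\infty)$ for all $K$-morphisms $\gamma:\PP^1_K\to X$. If $X$ is smooth and projective over $k$, then $\pi_0^{\A^1}(X)(K)=X(K)/R$ for finitely generated $K/k$ \cite[Theorem 2.4.3]{AM}. These are also the sections of the sheaf of birational connected components \cite[Section 3]{CR}. From $\A^1$-homotopy theory we need only this identification and the following consequence.

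\begin{theorem}[{\cite[Corollary 2.4.4]{AM}, \cite[Theorem 8.5.1]{KS}}]\label{known}
For a smooth projective $k$-variety $X$ the following are equivalent.
\begin{enumerate}
\item $X$ is $\A^1$-connected.
\item $X(K)/R$ is a single point for every field $K\supset k$.
\item The generic point $\eta\in X(k(X))$ is $R$-equivalent to a point of $X(k)$.
\end{enumerate}
\end{theorem}

Such a variety is rationally chain connected. In characteristic zero, a smooth projective rationally chain connected variety is separably rationally connected \cite[IV.3.3 and IV.3.10]{Ko96}.

\begin{definition}[{\cite{Po96}}]
A field $F$ is \emph{large} if every smooth $F$-curve with an $F$-point has infinitely many $F$-points.
\end{definition}

\begin{remark}\label{large}
\begin{enumerate}
\item If $F$ is large, every $F$-scheme of finite type with an $F((s))$-point has an $F$-point \cite[Proposition 1.1]{Po96}.
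\item The fraction field of a henselian local domain which is not a field is large \cite[Theorem 1.1]{Po10}.
\item Over a completion $F_v$, an \'etale morphism induces a local homeomorphism on $F_v$-points, and a smooth morphism induces an open map. In particular $F_v$ is large.
\item For any field $F$ and any finite set $S$ of places, $F$ is dense in $\prod_{v\in S}F_v$ (Artin--Whaples).
\end{enumerate}
\end{remark}

A morphism $\gamma:\PP^1\to X$ to a smooth variety is \emph{very free} if $H^1(\gamma^*T_X(-2))=0$.

\begin{theorem}[{Koll\'ar \cite[Theorem 23]{Ko04}}]\label{kollar}
Let $X$ be a smooth projective separably rationally connected variety over a large field $K$, and let $x,y\in X(K)$ be $R$-equivalent. Then there is a very free $K$-morphism $\gamma:\PP^1_K\to X$ with $\gamma(\infty)=x$ and $\gamma(0)=y$.
\end{theorem}

Koll\'ar states this in dimension at least three. The general case, including $x=y$, follows by applying his statement to the points $(x,p)$ and $(y,q)$ of $X\times\PP^3$, with $p\neq q$, and projecting to $X$. The next consequence is also his, for local fields \cite{Ko99}.

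\begin{corollary}\label{open}
If $X$ is smooth, projective and separably rationally connected over a completion $F_v$, the $R$-equivalence classes in $X(F_v)$ are open and closed.
\end{corollary}

\begin{proof}
Given $y$, take a very free $\gamma$ with $\gamma(0)=\gamma(\infty)=y$. Evaluation at $0$ is a morphism $\Hom(\PP^1,X;\infty\mapsto y)\to X$ which is smooth at $[\gamma]$ \cite[II.3.5]{Ko96}. So the class of $y$ contains a neighbourhood of $y$. All classes are therefore open, and hence closed.
\end{proof}

\section{Existence of rational curves and weak approximation}\label{existence}

In this section $F$ is a large field of any characteristic and $S$ is a non-empty finite set of places of $F$.

\begin{lemma}\label{accumulation}
Let $C$ be a smooth connected $F$-curve and $c\in C(F)$. For $v\in S$, let $W_v\subset C(F_v)$ be a neighbourhood of $c$. Then there is $p\in C(F)$, $p\neq c$, which lies in $W_v$ for every $v\in S$.
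\end{lemma}

\begin{proof}
Let $\overline C$ be the regular projective model of $C$, and $\tau$ a uniformiser at $c$. Take a large integer $d$ invertible in $F$. By Riemann--Roch there is $h\in F(C)$ whose polar divisor on $\overline C$ is $d\cdot c$. Scale it so that $h=\tau^{-d}(1+O(\tau))$.

\textbf{Step 1:} \emph{For each $v$ there is $B_v>0$ such that every $p\in C(F_v)\setminus\{c\}$ with $|h(p)|_v>B_v$ lies in $W_v$.}

Put $g=1/h$ and $V=\overline C\setminus\{h=0\}$. The ring $F[V]$ is free of rank $d$ over $F[g]$, and $c$ is the only zero of $g$. Choose generators $z_1,\dots,z_m$ of the $F$-algebra $F[V]$ which vanish at $c$. Each $z_j$ is nilpotent in $F[V]/(g)$. Its characteristic polynomial therefore gives an equation
\[
z_j^d+a_{j1}(g)z_j^{d-1}+\dots+a_{jd}(g)=0,\qquad a_{ji}\in F[g],\quad a_{ji}(0)=0 .
\]
Hence $z_j(p)\to0$ as $g(p)\to0$, for $p\in V(F_v)$. This proves the claim.

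\textbf{Step 2:} Let $r=|S|$. By Remark \ref{large}(4), choose $b_0,\dots,b_r\in F$ with
\[
|b_i-b_j|_v>2B_v\qquad\text{for all } i\neq j \text{ and all } v\in S.
\]
Consider the $F$-scheme
\[
Z=\{(p_0,\dots,p_r)\in(C\setminus\{c\})^{r+1}\ :\ h(p_0)+b_0=\dots=h(p_r)+b_r\}.
\]
As $d$ is invertible, we can write $h+b_i=u_i^{-d}$ with $u_i=\tau+O(\tau^2)\in F[[\tau]]$. The isomorphism $F[[\tau]]\to F[[s]]$ which sends $u_i$ to $s$ defines an $F((s))$-point of $C\setminus\{c\}$ at which $h+b_i=s^{-d}$. So $Z$ has an $F((s))$-point. By Remark \ref{large}(1) it has an $F$-point $(p_0,\dots,p_r)$.

We have $|h(p_i)-h(p_j)|_v>2B_v$ for $i\neq j$. So for each $v$, at most one index $i$ has $|h(p_i)|_v\leq B_v$. There are $r$ places and $r+1$ indices. Thus some $p_i$ has $|h(p_i)|_v>B_v$ for all $v\in S$, and Step 1 applies to it.
\end{proof}

\begin{proposition}\label{curve}
Let $X$ be a smooth projective separably rationally connected $F$-variety and $x\in X(F)$. For $v\in S$, let $\Omega_v\subset X(F_v)$ be an open set containing a point $R$-equivalent to $x$ over $F_v$. Then there is an $F$-morphism $\phi:\PP^1_F\to X$ with $\phi(\infty)=x$, and an element $t_0\in F$, such that $\phi(t_0)\in\Omega_v$ for every $v\in S$.
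\end{proposition}

\begin{proof}
\textbf{Step 1: the teeth.} Let $M\subset\Hom(\PP^1,X;\infty\mapsto x)$ be the open subscheme of very free morphisms. It is smooth over $F$. Fix $v\in S$. By Theorem \ref{kollar} over $F_v$, the open set
\[
\{\gamma\in M(F_v):\gamma(0)\in\Omega_v\}
\]
is not empty. Choose an \'etale $F$-morphism to some $\A^m_F$, defined on a Zariski neighbourhood of one of its points. By Remark \ref{large}(3) and the density of $F^m$ in $F_v^m$, the set contains a point $\gamma_v$ lying over an $F$-point of $\A^m_F$. This $\gamma_v$ is defined over a subfield $L_v\subset F_v$ which is finite and separable over $F$. We have obtained very free morphisms
\[
\gamma_v:\PP^1_{L_v}\to X_{L_v},\qquad \gamma_v(\infty)=x,\qquad \gamma_v(0)\in\Omega_v .
\]

\textbf{Step 2: the comb.} Write $L_v=F(a_v)$, and let $P_v\in F[t]$ be the minimal polynomial of $a_v$. Since $F$ is infinite, we may translate the $a_v$ by elements of $F$ so that the $P_v$ are distinct. Then $P=\prod_vP_v$ is separable.

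Let $\Sigma$ be the blow-up of $\PP^1_t\times\A^1_\varepsilon$ along $\{P(t)=\varepsilon=0\}$. It is flat and projective over $\A^1_\varepsilon$, and its fibres over $\varepsilon\neq0$ are equal to $\PP^1_t$. Over $t\neq\infty$ it is given by $P(t)U_0=\varepsilon U_1$ in $\A^2\times\PP^1$. Put $u=U_1/U_0$. The fibre over $\varepsilon=0$ is the nodal curve
\[
\Sigma_0=C_0\cup\bigcup_{v\in S}E_v .
\]
Here $C_0\cong\PP^1_t$, the curve $E_v$ is $\PP^1_{L_v}$ with coordinate $u$, and $E_v$ meets $C_0$ transversally at $u=\infty$. Define an $F$-morphism $\phi_0:\Sigma_0\to X$ to be constant, equal to $x$, on $C_0$, and to be $\gamma_v$ on $E_v$.

Let $\sigma_\infty$ be the section $t=\infty$ of $\Sigma\to\A^1$. With $n=\dim X$, there is an exact sequence
\[
0\to\bigoplus_v\gamma_v^*T_X(-1)\to\phi_0^*T_X(-\sigma_\infty)\to\OO_{C_0}(-1)^{\oplus n}\to0 .
\]
So $H^1(\Sigma_0,\phi_0^*T_X(-\sigma_\infty))=0$. By \cite[II.1.7]{Ko96}, the scheme
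\[
H=\Hom_{\A^1}(\Sigma,\,X\times\A^1;\ \sigma_\infty\mapsto x)
\]
is smooth over $\A^1$ at the $F$-point $c=[\phi_0]$. Complete $\varepsilon$ to a system of \'etale coordinates at $c$, set the other coordinates equal to zero, and shrink. This gives a smooth connected curve $C\subset H$ through $c$ on which $c$ is the only zero of $\varepsilon$.

\textbf{Step 3: the smoothing.} Since $a_v\in F_v$ is a root of $P$, the equations $t=a_v$, $u=0$ define a section $\sigma_v$ of $\Sigma_{F_v}\to\A^1_{F_v}$. Evaluating the universal morphism along this section gives a morphism
\[
e_v:C_{F_v}\to X_{F_v},\qquad e_v(c)=\gamma_v(0)\in\Omega_v .
\]
Apply Lemma \ref{accumulation} with $W_v=e_v^{-1}(\Omega_v)$. We get $p\in C(F)$ with $\varepsilon(p)\neq0$ and $e_v(p)\in\Omega_v$ for all $v$. The point $p$ is an $F$-morphism $\phi:\PP^1_t\to X$ with
\[
\phi(\infty)=x,\qquad \phi(a_v)=e_v(p)\in\Omega_v\quad(v\in S).
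\]
By Remark \ref{large}(4), there is $t_0\in F$ so close to each $a_v$ that $\phi(t_0)\in\Omega_v$ for all $v$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{approx}}]
Let $\mathcal R$ be the set of families $(y_v)$ for which a point $x$ as in the statement exists. It contains $X(F)$ and is a union of products of $R$-equivalence classes. By Corollary \ref{open} it is open and closed. By Proposition \ref{curve}, $X(F)$ is dense in it.
\end{proof}

\begin{remark}
Proposition \ref{curve} gives more: for each $x\in X(F)$, the $R$-equivalence class of $x$ in $X(F)$ is dense in the product of its classes in the $X(F_v)$. This is the conclusion of \cite[Theorem 3]{Saw} for absolute values. There the variety is a simply connected group and the field is arbitrary.
\end{remark}

\section{Power series and $R$-equivalence}\label{series}

Let $X\subset\PP^N_k$ be a projective variety with homogeneous ideal $I$.

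\begin{definition}
A \emph{formal solution} of $X$ is a non-zero $f\in k[[x_0,\dots,x_m]]^{N+1}$, for some $m$, with $G(f)=0$ for all homogeneous $G\in I$. Let $K\supset k$ be a field and let $\alpha\in(sK[[s]])^{m+1}$ be an arc with $f(\alpha)\neq0$. The coefficient of the lowest power of $s$ in $f(\alpha)$ defines a point $\lim_\alpha f\in X(K)$. We call it a \emph{limit of $f$ over $K$}.
\end{definition}

The next lemma is a form of the standard argument for the birational invariance of $R$-equivalence.

\begin{lemma}\label{limits}
A formal solution $f$ has a limit over $k$. For every $K\supset k$, any two limits of $f$ over $K$ are $R$-equivalent in $X(K)$.
\end{lemma}

\begin{proof}
Since $k$ is infinite, the lowest homogeneous part of $f$ is non-zero at some $b\in k^{m+1}$. The arc $sb$ gives a limit over $k$.

Let $\alpha,\beta$ be arcs over $K$ along which $f$ does not vanish, and let $T=\Spec K[[s,t]]$. The tuple $f(\alpha(s)+\beta(t))$ defines a rational map $T\dashrightarrow X_K$. This map is defined at the generic points of the two coordinate axes, and its restrictions to them are $f(\alpha)$ and $f(\beta)$. After a finite sequence $T'\to T$ of blow-ups of closed points it becomes a morphism \cite[Tag 0C5H]{Stacks}. The axes lift to $T'$ by properness. Their closed points are then $K$-points of the closed fibre of $T'$, with images $\lim_\alpha f$ and $\lim_\beta f$.

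It remains to see that all $K$-points of this closed fibre are $R$-equivalent in it. This follows by induction on the number of blow-ups. At each step, a non-constant morphism from $\PP^1_K$ to the closed fibre lifts to the blow-up, and two distinct $K$-points with the same image lie on an exceptional curve isomorphic to $\PP^1_K$.
\end{proof}

To produce formal solutions we use the following valued field. Let $\Phi\in k[x_0,\dots,x_m]$ be an irreducible form, $m\geq 1$, and let $K$ be the function field of $\{\Phi=0\}\subset\PP^m_k$. Put
\[
A_\Phi=k\langle x_0,\dots,x_m\rangle,\qquad F=\Frac A_\Phi .
\]
The field $F$ is large by Remark \ref{large}(2). For a homogeneous prime ideal $J\subset k[x]$, the ideal $Jk[[x]]$ consists of the series whose homogeneous parts all lie in $J$. It is prime, as one sees from lowest terms, and $Jk[[x]]\cap k\langle x\rangle=Jk\langle x\rangle$ by faithful flatness. In particular $\Phi$ is prime in $A_\Phi$. It defines a discrete valuation $v$ of $F$, with residue field $\kappa=\Frac(A_\Phi/\Phi)$. The field $K$ is the subfield of $\kappa$ generated by the ratios of the $x_i$.

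Since $\kappa/k$ is separable, we can choose a $k$-algebra section $\kappa\to\widehat\OO_v$ of the reduction map. Through it we regard $X(K)$ as a subset of $X(F_v)$.

\begin{lemma}\label{test}
Suppose $y\in X(K)$ lies in the closure of $X(F)$ in $X(F_v)$. Then there is a formal solution $f\in A_\Phi^{N+1}$ whose reduction modulo $\Phi$ is non-zero and is a system of homogeneous coordinates of $y\in X(\kappa)$. Moreover $y$ is a limit of $f$ over $K$.
\end{lemma}

\begin{proof}
The points of $X(F_v)=X(\widehat\OO_v)$ with reduction $y$ form a neighbourhood of $y$. So one of them is an $F$-point. Choose its coordinates $f_i$ in $A_\Phi$, not all divisible by $\Phi$. This proves the first assertion.

Let $a\in K^{m+1}$ be homogeneous coordinates of the generic point of $\{\Phi=0\}$. The substitution $x\mapsto sa$ is injective on $A_\Phi/\Phi$. It induces an embedding $\kappa\to K((s))$ which is the identity on $K$. So $f(sa)$ is non-zero and represents the constant point $y$.
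\end{proof}

\section{Characterisation of $\A^1$-connected varieties}\label{charac}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
We prove $(1)\Rightarrow(2)\Rightarrow(4)\Rightarrow(3)\Rightarrow(5)\Rightarrow(1)$.

$(1)\Rightarrow(2)$. By Theorem \ref{known}, $X$ has a $k$-point, it is separably rationally connected, and each $X(F_v)$ is a single $R$-equivalence class. Apply Theorem \ref{approx}.

$(2)\Rightarrow(4)$. Let $n=\dim X$. If $N=n$, take $f_i=x_i$. Otherwise, after a linear change of coordinates, the projection $(x_0:\dots:x_{n+1})$ maps $X$ birationally onto a hypersurface $\{\Phi=0\}\subset\PP^{n+1}$. Then $K=k(X)$ and $I\cap k[x_0,\dots,x_{n+1}]=(\Phi)$. Hence $\widehat I\cap A_\Phi=(\Phi)$, and we have inclusions
\[
k(X)\subset\kappa\subset\Frac\big(k[[x_0,\dots,x_N]]/\widehat I\,\big).
\]
Over the last field, the generic point $\eta$ of $X$ is $(x_0:\dots:x_N)$. By (2), Lemma \ref{test} applies to $y=\eta$. The tuple $f$ which it provides satisfies (a), (b) and (c) of Definition \ref{retraction}, and its entries lie in $A_\Phi\subset k\langle x_0,\dots,x_N\rangle$.

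$(4)\Rightarrow(3)$. Put $A=k\langle x_0,\dots,x_N\rangle$, and let $f$ be an algebraic retraction. Choose $i$ with $f_i\notin\widehat I$. Let $g$, of degree $d$, be the first homogeneous part of $f_i$ which is not in $I$. Thus
\begin{equation}\label{leading}
f_i\in g+IA+(x_0,\dots,x_N)^{d+1}A .
\end{equation}
Put $U=X\setminus\{g=0\}$. Let $(B,\mathfrak m)$ be a henselian local $k$-algebra, $\mathfrak p$ a prime and $y\in U(\kappa(\mathfrak p))$. If $\mathfrak p=\mathfrak m$, then $y$ lifts because $U$ is smooth.

Otherwise choose $\mu\in\mathfrak m\setminus\mathfrak p$, and choose $a\in B^{N+1}$ whose reduction modulo $\mathfrak p$ is a system of homogeneous coordinates of $y$. Then $\lambda=\mu\,g(a)$ lies in $\mathfrak m\setminus\mathfrak p$. As $B$ is henselian, $x\mapsto\lambda a$ extends to a local homomorphism $\theta:A\to B$, and $\theta(IA)\subset\mathfrak p$. By \eqref{leading}, there is $b\in B$ with
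\[
\theta(f_i)\equiv\lambda^dg(a)+\lambda^{d+1}b=\lambda^dg(a)(1+\mu b)\pmod{\mathfrak p}.
\]
So $\theta(f_i)\notin\mathfrak p$. By (a), $\theta(f)$ defines a point of $X(B_{\mathfrak p})$. By (b) and the equality $\widehat I\cap A=IA$, its reduction is $y$. It lies in $U(B_{\mathfrak p})$ because $B_{\mathfrak p}$ is local.

$(3)\Rightarrow(5)$. Take $B=k[[x_0,\dots,x_N]]$, $\mathfrak p=\widehat I$ and $y=(x_0:\dots:x_N)$. This point lies over the generic point of $X$, hence in $U$. Lift it to $B_{\mathfrak p}$ and clear denominators, which lie outside $\mathfrak p$. The result is a formal retraction.

$(5)\Rightarrow(1)$. Let $f=\sum_ef^{(e)}$ be a formal retraction, decomposed into homogeneous parts. Let $a\in k(X)^{N+1}$ be homogeneous coordinates of $\eta$. A form vanishes at $a$ exactly when it lies in $I$. So $f(sa)=\sum_es^ef^{(e)}(a)$ is non-zero by (c), and every vector $f^{(e)}(a)$ is a multiple of $a$ by (b). Thus $\eta$ is a limit of $f$ over $k(X)$. By Lemma \ref{limits} it is $R$-equivalent to a $k$-point. By Theorem \ref{known}, $X$ is $\A^1$-connected.
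\end{proof}

\begin{remark}\label{classical}
We justify the comparison with retract rationality made in the introduction. Condition (3) for all local $k$-algebras is Saltman's criterion \cite[Theorem 3.8]{Sal}. A retract rational $X$ inherits weak approximation over every field from affine space. If weak approximation holds over every field, the proof of $(2)\Rightarrow(4)$ works with $k[x_0,\dots,x_{n+1}]$ in place of $A_\Phi$, and gives a polynomial retraction. Finally, a polynomial retraction is a rational map $\A^{N+1}\dashrightarrow X$ which restricts to the projection on a dense open subset of the cone. This projection has a rational section meeting that subset, so $X$ is retract rational.
\end{remark}

The first application concerns open varieties, such as those studied in \cite{CR}.

\begin{corollary}
Every $\A^1$-connected smooth $k$-variety, and in particular every $\A^1$-contractible one, satisfies weak approximation over every large field $F\supset k$.
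\end{corollary}

\begin{proof}
Let $Y$ be such a variety, and let $\overline Y\supset Y$ be a smooth proper compactification. The variety $Y$ has a $k$-point, which has the same class as the generic point in $\pi_0^{\A^1}(Y)(k(Y))$. By \cite[Theorem 2.4.3]{AM}, which holds for proper varieties, these two points are $R$-equivalent in $\overline Y(k(Y))$. The sets of $R$-equivalence classes are birational invariants of smooth proper varieties \cite{CTS,KS}. So a smooth projective model of $Y$ is $\A^1$-connected by Theorem \ref{known}. Weak approximation is a birational property of smooth varieties, and Theorem \ref{main} applies.
\end{proof}

The second concerns Noether's problem.

\begin{corollary}
Let $G$ be a finite group, $V$ a faithful representation of $G$ over $k$, and $X$ a smooth projective model of $V/G$. Then $X$ is $\A^1$-connected if and only if
\[
H^1(F,G)\to\prod_{v\in S}H^1(F_v,G)
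\]
is surjective for every large field $F\supset k$ and every finite set $S$ of places of $F$.
\end{corollary}

\begin{proof}
We recall why, for a given $F$, this surjectivity is equivalent to weak approximation. Let $V^\circ$ be the locus where $G$ acts freely, and $Y=V^\circ/G$. For a $G$-torsor $T$ over a field $L\supset k$, the twist $V^\circ_T$ is a dense open subset of an affine space, by Hilbert's Theorem 90. It is \'etale over $Y_L$, and the image of $V^\circ_T(L)$ is the set of points of $Y(L)$ with fibre $T$. For $L=F_v$ this set is non-empty and open. So weak approximation implies surjectivity. Conversely, given points $y_v\in Y(F_v)$, choose $T$ over $F$ inducing their fibres, lift the $y_v$ to $V^\circ_T$, and approximate there. Now use Theorem \ref{main}.
\end{proof}

\begin{remark}\label{remains}
The lowest non-zero homogeneous part of a formal retraction satisfies (a) and (b) of Definition \ref{retraction}. It is a polynomial retraction unless all its entries lie in $I$, and our construction does not exclude this. By Theorem \ref{main} and Remark \ref{classical}, the question of Asok and Morel for smooth projective varieties in characteristic zero is equivalent to the following one.
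\end{remark}

\begin{question}
If $X$ admits an algebraic retraction, does it admit a polynomial one?
\end{question}

By the same results, a counterexample would have to fail weak approximation at one place of a purely transcendental extension of $k$, while satisfying it over every large field.

\section{Characterisation of rationally connected varieties}\label{rc}

A projective variety is unirational if and only if its generic point is a limit, over some extension of its function field, of a formal solution consisting of polynomials. Indeed, such a solution defines a dominant rational map, and a unirational parametrisation by forms is such a solution. Allowing power series gives exactly rational connectedness.

\begin{theorem}\label{rcthm}
For a smooth projective $k$-variety $X$ with a $k$-point, the following are equivalent.
\begin{enumerate}
\item $X$ is rationally connected.
\item For every large field $F\supset k$ and every non-empty finite set $S$ of places, the closure of $X(F)$ in $\prod_{v\in S}X(F_v)$ is open.
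\item The generic point of $X$ is a limit of a formal solution over some field $K\supset k(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$ is contained in Theorem \ref{approx}.

$(1)\Rightarrow(3)$. Let $x\in X(k)$. The points $\eta$ and $x$ are joined by a rational curve over the algebraic closure of $k(X)$. So they are $R$-equivalent over a finite extension $K$ of $k(X)$. Write $K$ as the function field of an integral hypersurface $\{\Phi=0\}$, and form $F$ and $v$ as in Section \ref{series}. Since $K\subset F_v$, Theorem \ref{approx} puts $\eta$ in the closure of $X(F)$. Apply Lemma \ref{test}.

$(3)\Rightarrow(1)$. By Lemma \ref{limits}, the geometric generic point is joined to a $k$-point by a chain of rational curves. So $X$ is rationally chain connected, and hence rationally connected.

$(2)\Rightarrow(1)$. Suppose $X$ is not rationally connected, and let $K\supset k$ be uncountable and algebraically closed. By \cite[Corollary 1.4]{GHS}, there is a dominant rational map $\pi:X_K\dashrightarrow Z$ to a smooth projective non-uniruled variety of positive dimension. Choose $x\in X(K)$ such that $\pi$ is defined and smooth at $x$, and $z=\pi(x)$ lies on no rational curve. Let $\zeta$ be a regular function on an affine neighbourhood $Z_0$ of $z$, with $\zeta(z)=0$ and $d\zeta(z)\neq0$.

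Take the large field $F=\Frac K[[s,t]]$ with its $t$-adic place $v$, so that $\widehat\OO_v=K((s))[[t]]$. Suppose $Q\in X(F)$ reduces to $x$. As in Lemma \ref{limits}, resolve $\pi\circ Q$ to a morphism $T'\to Z$, where $T'\to\Spec K[[s,t]]$ is a sequence of blow-ups of closed points. The closed fibre of $T'$ is a point or a connected union of rational curves, and its image contains $z$. So its image is $\{z\}$. By properness $T'$ maps into $Z_0$, and therefore
\[
\zeta(\pi(Q))\in H^0(T',\OO)=K[[s,t]].
\]
The ring $K[[s,t]]$ is closed in $K((s))[[t]]$. So the same conclusion holds for every $Q$ in the closure of $X(F)$ which reduces to $x$.

On the other hand, $\zeta\circ\pi$ is part of a system of \'etale coordinates at $x$. For every $m\geq1$ there is thus a point $Q_m\in X(\widehat\OO_v)$, congruent to $x$ modulo $t^m$, with $\zeta(\pi(Q_m))=t^m/s$. These points lie outside the closure of $X(F)$ and converge to $x\in X(F)$. So the closure is not open.
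\end{proof}

\end{document}
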